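\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath, amsthm}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{definition}{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\ns}{\mathrm{NS}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\rest}{{\restriction}}
\newcommand{\p}{\mathcal{P}}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\cov}{cov}

\title{The continuum under a dense nonstationary ideal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove in ZFC that if the nonstationary ideal on $\omega_1$ is $\omega_1$-dense, then $2^{\aleph_0}=\aleph_2$ and $L(\p(\omega_1))$ satisfies the axiom of choice. The first conclusion settles a question of Woodin.
\end{abstract}

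\maketitle

\section{Introduction}

In \cite{laver}, Eskew used two Laver collapses to turn a huge cardinal into a successor cardinal $\kappa$ carrying a saturated ideal, and he computed its quotient algebra. The least possible density of such a quotient is $\kappa$, and this is attained in the models of \cite{dense,eh}, compatibly with GCH. For the nonstationary ideal $\ns$ on $\omega_1$, minimal density is a restriction on cardinal arithmetic: Shelah \cite{shelah} proved that if $\ns$ is $\omega_1$-dense, then $2^{\aleph_0}=2^{\aleph_1}$. Woodin \cite{woodin} obtained the density of $\ns$ by forcing with $\mathbb Q_{\max}$ over a model of determinacy, and Lietz \cite{lietz} later forced it from large cardinals. The continuum is $\aleph_2$ in both models, and Woodin \cite[Chapter 11]{woodin} asked whether this must be so. Saturation alone gives no upper bound, since it survives adding any number of Cohen reals \cite{bt}. We show that the answer to Woodin's question is yes, with no further hypotheses. A local version of the following appears below as Theorem~\ref{main}.

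\begin{theorem*}
If $\ns$ is $\omega_1$-dense, then $2^{\aleph_0}=2^{\aleph_1}=\aleph_2$, and there is a well-ordering of $\p(\omega_1)$ that is definable over $H_{\omega_2}$ from a parameter.
\end{theorem*}

The method also applies to larger quotients. Corollary~\ref{saturated} shows that if $\ns$ is saturated and its quotient has density $d<\aleph_\omega$, then $2^{\aleph_1}=\max(d,\aleph_2)$. This may be compared with the lower bounds of Gitik and Shelah \cite{gs} on the Cohen and measure algebras that occur as quotients by ideals.

The proof has two parts. Under density, every $\omega_1$-sequence of reals can be predicted from its initial segments with the help of a club. This is the idea behind Shelah's theorem; we diagonalize against it to show that there are no more reals than there are sets in a base for the club filter. An argument of Cummings and Shelah \cite{cs} then gives a base of size $\aleph_2$. Only the second part is special to $\ns$. We do not settle whether an arbitrary $\omega_1$-dense ideal on $\omega_1$ bounds the continuum.

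We refer to \cite{jech} for background. All ideals are proper ideals on $\omega_1$ that contain the countable sets, and $I^*$ is the filter dual to $I$. An ideal is \emph{normal} if it is closed under the diagonal unions $\nabla_{i\in J}X_i=\{\delta : \exists i\in J\cap\delta\ (\delta\in X_i)\}$, where $J\subseteq\omega_1$. A normal ideal is countably complete and contains $\ns$. We call $I$ \emph{saturated} if $\p(\omega_1)/I$ has the $\omega_2$-chain condition. A family $\mathcal B$ of $I$-positive sets is \emph{dense} if for every $I$-positive $X$ there is $S\in\mathcal B$ with $S\setminus X\in I$. The \emph{density} of $I$ is the least size of a dense family, and $I$ is \emph{$\omega_1$-dense} if its density is at most $\aleph_1$, which implies that it is saturated. A \emph{base} for $I^*$ is a subfamily such that every set in $I^*$ contains one of its members, and $\cof(I)$ is the least size of a base. For stationary $T$, $\ns\rest T$ is the normal ideal $\{X : X\cap T\in\ns\}$. Finally, $\cov(d)$ denotes the cofinality of $([d]^{\leq\aleph_1},\subseteq)$. Recall that $\cov(\aleph_n)\leq\aleph_n$ for $n<\omega$.

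\section{The prediction}

Throughout this section, $I$ is a normal ideal. We say that a sequence $\vec S=\la S_i : i<\omega_1\ra$ of subsets of $\omega_1$ \emph{supports} a set $A\subseteq\omega_1$ if there is $J\subseteq\omega_1$ such that $S_i\setminus A\in I$ for all $i\in J$, and $A\setminus\nabla_{i\in J}S_i\in I$.

\begin{lemma}
\label{support}
Suppose $I$ is saturated, $\mathcal B$ is dense, and $A\subseteq\omega_1$. There is $\mathcal A\subseteq\mathcal B$ of size at most $\aleph_1$ such that $A$ is supported by every $\vec S$ whose range includes $\mathcal A$.
\end{lemma}

\begin{proof}
Let $\mathcal A$ be maximal among the subfamilies of $\{S\in\mathcal B : S\setminus A\in I\}$ whose pairwise intersections are in $I$. By saturation, $|\mathcal A|\leq\aleph_1$. Given $\vec S$, let $J=\{i : S_i\in\mathcal A\}$ and $X=A\setminus\nabla_{i\in J}S_i$. Then $X\cap S_i\subseteq i+1$ for all $i\in J$. If $X$ were positive, any $S\in\mathcal B$ with $S\setminus X\in I$ could be added to $\mathcal A$.
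\end{proof}

\begin{definition}[Prediction]
Let $\vec S=\la S_i : i<\omega_1\ra$ be a sequence of subsets of $\omega_1$, and let $C\subseteq\omega_1$ and $\delta<\omega_1$.
\begin{enumerate}
\item For $a\subseteq\delta$, the pair $(\vec S,C)$ \emph{accepts} $(\delta,a)$ if there is $i<\delta$ such that $\delta\in S_i$ and $S_i\cap C\cap(i,\delta)\subseteq a$.
\item For a sequence $\vec x=\la x_\alpha : \alpha<\delta\ra$ of subsets of $\omega$, $\Phi(\vec S,C,\vec x)$ is the set of $k<\omega$ such that $(\vec S,C)$ accepts $(\delta,\{\alpha<\delta : k\in x_\alpha\})$.
\end{enumerate}
\end{definition}

The next lemma is a form of the observation underlying Shelah's theorem \cite{shelah}. It will matter that $C$ may be any subset of $D$.

\begin{lemma}
\label{correct}
Suppose $\vec S$ supports $A$. There is $D\in I^*$ such that for every $C\subseteq D$, the following holds for all but nonstationarily many $\delta\in C$:
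$$\delta\in A\iff(\vec S,C)\text{ accepts }(\delta,A\cap\delta).$$
\end{lemma}

\begin{proof}
Let $J$ witness that $\vec S$ supports $A$. Let $D$ be the complement of
$$\big(A\setminus\nabla_{i\in J}S_i\big)\cup\nabla_{i\in J}(S_i\setminus A).$$
By normality, $D\in I^*$. Fix $C\subseteq D$.

Suppose $\delta\in C\cap A$. Since $\delta\in D$, there is $i\in J\cap\delta$ with $\delta\in S_i$. Any $\alpha\in S_i\cap C\cap(i,\delta)$ is a member of $D$ above $i$, so $\alpha\notin S_i\setminus A$, and thus $\alpha\in A$. Therefore $(\delta,A\cap\delta)$ is accepted.

Now let $E$ be the set of $\delta\in C\setminus A$ for which $(\delta,A\cap\delta)$ is accepted. For $\delta\in E$, let $i(\delta)<\delta$ be a witness. Then $\delta$ is the least element of $(S_{i(\delta)}\cap C)\setminus A$ above $i(\delta)$. So $\delta\mapsto i(\delta)$ is injective and regressive, and $E$ is nonstationary by Fodor's Lemma.
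\end{proof}

\begin{lemma}
\label{diagonal}
Suppose $\mathcal C$ is a base for $I^*$, and $\mathcal K$ is a family of $\omega_1$-sequences such that any countably many subsets of $\omega_1$ are supported by a single member of $\mathcal K$. Then there is a sequence $\vec x$ of subsets of $\omega$, of countable length, such that
$$\p(\omega)=\{\Phi(\vec S,C,\vec x) : \vec S\in\mathcal K,\ C\in\mathcal C\}.$$
\end{lemma}

\begin{proof}
Suppose not. Then we can recursively choose $x_\delta\subseteq\omega$ for $\delta<\omega_1$ so that
$$x_\delta\neq\Phi(\vec S,C,\la x_\alpha : \alpha<\delta\ra)\quad\text{for all }\vec S\in\mathcal K\text{ and }C\in\mathcal C.$$
For $k<\omega$, let $A_k=\{\delta : k\in x_\delta\}$. Take $\vec S\in\mathcal K$ that supports every $A_k$, and let $D_k\in I^*$ be given by Lemma~\ref{correct} for $A_k$. Take $C\in\mathcal C$ contained in $\bigcap_k D_k$. Since $C$ is stationary, there is $\delta\in C$ at which the equivalence of Lemma~\ref{correct} holds for all of the $A_k$. This says that $x_\delta=\Phi(\vec S,C,\la x_\alpha : \alpha<\delta\ra)$, contrary to the choice of $x_\delta$.
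\end{proof}

\begin{corollary}
\label{cofinality}
If $I$ is saturated and has density $d$, then $2^{\aleph_0}\leq\cof(I)\cdot\cov(d)$. In particular, if $I$ is $\omega_1$-dense, then $2^{\aleph_0}\leq\cof(I)$.
\end{corollary}

\begin{proof}
Let $\mathcal B$ be a dense family of size $d$, and take $\cov(d)$ many nonempty sets forming a cofinal subset of $[\mathcal B]^{\leq\aleph_1}$. Enumerate each of them in length $\omega_1$, allowing repetitions, and let $\mathcal K$ be the set of these enumerations. By Lemma~\ref{support}, $\mathcal K$ satisfies the hypothesis of Lemma~\ref{diagonal}.
\end{proof}

\section{The main result}

By a \emph{system} we mean a sequence $\vec s=\la s_\gamma : 0<\gamma<\omega_2\ra$ in which each $s_\gamma$ maps $\omega_1$ onto $\gamma$. A system determines the \emph{canonical functions} $h_\gamma:\omega_1\to\omega_1$ for $\gamma<\omega_2$, where $h_0$ is constantly $0$ and
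$$h_\gamma(\delta)=\sup_{i<\delta}\big(h_{s_\gamma(i)}(\delta)+1\big).$$
We need the following standard properties.
\begin{enumerate}
\item[(a)] Each $h_\gamma$ is non-decreasing.
\item[(b)] If $\beta<\gamma$, then $h_\beta(\delta)<h_\gamma(\delta)$ for all sufficiently large $\delta$.
\item[(c)] A change of system alters $h_\gamma$ only on a nonstationary set.
\item[(d)] If $f\leq h_\gamma$ on a stationary set $U$, then for some $\beta\leq\gamma$, $f=h_\beta$ on a stationary subset of $U$.
\end{enumerate}
Property (a) follows by induction on $\gamma$, and (b) holds for all $\delta>i$ when $s_\gamma(i)=\beta$. Property (c) follows by induction using diagonal intersections, since two surjections from $\omega_1$ onto $\gamma$ give the same image of $\delta$ for club many $\delta$. For (d), take the least $\beta$ such that $f\leq h_\beta$ on a stationary subset of $U$. If $f<h_\beta$ on a stationary subset of $U$, then Fodor's Lemma gives a single $i$ with $f\leq h_{s_\beta(i)}$ on a stationary subset of $U$, contradicting minimality.

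We say that \emph{bounding} holds if for every $f:\omega_1\to\omega_1$ there is $\gamma<\omega_2$ such that $f\leq h_\gamma$ on a club. By (c), this does not depend on the system. Let us also fix $\vec e=\la e_\alpha : \alpha<\omega_1\ra$, where each $e_\alpha:\omega\to\omega_1$ has range including $\alpha$. The following fact is well known.

\begin{prop}
\label{bounding}
If $\ns$ is saturated, then bounding holds.
\end{prop}

\begin{proof}
Given $f$, let $B_\gamma=\{\delta : f(\delta)\leq h_\gamma(\delta)\}$. By (b), these sets increase modulo countable sets. By saturation, there is $\gamma$ such that $B_\beta\setminus B_\gamma\in\ns$ for all $\beta<\omega_2$. Suppose $U=\omega_1\setminus B_\gamma$ is stationary. For each $\beta<\omega_2$, we have $h_\beta<f$ at all but nonstationarily many points of $U$, so there is $n_\beta<\omega$ such that
$$U_\beta=\{\delta\in U : h_\beta(\delta)=e_{f(\delta)}(n_\beta)\}$$
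is stationary. The value of $n_\beta$ is the same for $\aleph_2$ many $\beta$. By (b), the corresponding sets $U_\beta$ have pairwise countable intersections, contradicting saturation.
\end{proof}

For $\gamma<\omega_2$ and $\eta<\omega_1$, define the club
$$C_{\gamma,\eta}=\{\alpha<\omega_1 : \alpha>\eta\text{ and }h_\gamma[\alpha]\subseteq\alpha\}.$$
The argument for the next lemma is taken from Cummings and Shelah \cite{cs}, who used it to compare domination modulo clubs with eventual domination. Their bound involves an $\omega$-th power, which property (b) lets us avoid.

\begin{lemma}
\label{base}
If bounding holds, then for any system, the sets $C_{\gamma,\eta}$ form a base for the club filter. In particular, $\cof(\ns)\leq\aleph_2$.
\end{lemma}

\begin{proof}
Let $E_0$ be a club. Given a club $E_n$, let $f_n(\delta)=\min(E_n\setminus(\delta+1))$, and choose $\gamma_n<\omega_2$ and a club $E_{n+1}\subseteq E_n$ such that $f_n\leq h_{\gamma_n}$ on $E_{n+1}$. Take $\gamma<\omega_2$ above all of the $\gamma_n$. By (b), there is $\eta\in\bigcap_n E_n$ such that $h_{\gamma_n}(\delta)\leq h_\gamma(\delta)$ for all $n<\omega$ and all $\delta\geq\eta$.

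Fix $\delta\geq\eta$. The ordinals $\epsilon_n=\max(E_n\cap(\delta+1))$ are at least $\eta$ and form a non-increasing sequence, so $\epsilon_n=\epsilon_{n+1}$ for some $n$. Call this ordinal $\epsilon$. Then $\epsilon\in E_{n+1}$, and $E_n$ has no points in $(\epsilon,\delta]$. Using (a) at the last step,
$$f_0(\delta)\leq f_n(\delta)=f_n(\epsilon)\leq h_{\gamma_n}(\epsilon)\leq h_\gamma(\epsilon)\leq h_\gamma(\delta).$$
Thus if $\alpha\in C_{\gamma,\eta}$, then $\delta<f_0(\delta)<\alpha$ for all $\delta\in[\eta,\alpha)$. So $\alpha$ is a limit point of $E_0$, and we conclude that $C_{\gamma,\eta}\subseteq E_0$.
\end{proof}

By Proposition~\ref{bounding}, the theorem stated in the introduction follows from the case $T=\omega_1$ of the next one. Clause (3) is an analogue of the result of Caicedo and Veli\v ckovi\'c \cite{cv} on inner models of the bounded proper forcing axiom that compute $\omega_2$ correctly.

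\begin{theorem}
\label{main}
Assume bounding. Suppose $T\subseteq\omega_1$ is stationary, and $\vec S=\la S_i : i<\omega_1\ra$ lists subsets of $T$ that form a dense family for $\ns\rest T$. Then:
\begin{enumerate}
\item $2^{\aleph_1}=\aleph_2$.
\item There is a surjection from $\omega_2$ onto $\p(\omega_1)$ that is definable over $H_{\omega_2}$ from a parameter. Hence $L(\p(\omega_1))$ satisfies the axiom of choice.
\item If $N$ is an inner model of $\mathrm{ZFC}$ with $\vec S\in N$ and $\omega_2^N=\omega_2$, then there are $a\in N$ and a real $r$ such that $\p(\omega_1)\subseteq L[a,r]$.
\item If $T=\omega_1$, then $2^{\aleph_0}=\aleph_2$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $I=\ns\rest T$, and let $\vec s$ be any system. By Lemma~\ref{support}, $\vec S$ supports every subset of $\omega_1$. By Lemma~\ref{base}, the sets $T\cap C_{\gamma,\eta}$ form a base for $I^*$. Let $\vec x$ be given by Lemma~\ref{diagonal} for this base and $\mathcal K=\{\vec S\}$. For $\gamma<\omega_2$ and $\eta<\omega_1$, put
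$$r_{\omega_1\cdot\gamma+\eta}=\Phi(\vec S,C_{\gamma,\eta},\vec x).$$
Since each $S_i$ is contained in $T$, this is the same as $\Phi(\vec S,T\cap C_{\gamma,\eta},\vec x)$. Therefore $\la r_\xi : \xi<\omega_2\ra$ enumerates $\p(\omega)$.

We pass from subsets of $\omega$ to subsets of $\omega_1$ in the manner of Jech and Prikry \cite{jp}. For $0<\zeta<\omega_2$, $\beta,\gamma<\omega_2$ and $\eta,i<\omega_1$, let
$$F(\zeta,\beta,\gamma,\eta,i)=\bigcup\big\{e_\delta[r_{s_\zeta(h_\beta(\delta))}] : \delta\in S_i\cap C_{\gamma,\eta}\big\}.$$
We claim that $F$ is onto $\p(\omega_1)$. Let $A\subseteq\omega_1$. For each $\delta<\omega_1$, choose $\xi_\delta<\omega_2$ such that $e_\delta[r_{\xi_\delta}]=A\cap\delta$. Take $\zeta<\omega_2$ above all of the $\xi_\delta$, and take $f:\omega_1\to\omega_1$ such that $s_\zeta(f(\delta))=\xi_\delta$ for all $\delta$. By bounding and (d), there is $\beta$ such that $f=h_\beta$ on a stationary subset of $T$. By density and Lemma~\ref{base}, there are $i,\gamma,\eta$ such that $f=h_\beta$ on $S_i\cap C_{\gamma,\eta}$. This set is unbounded, so $F(\zeta,\beta,\gamma,\eta,i)=A$. This proves the claim and (1).

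Note that each value of $F$ is computed by an absolute recursion from $\vec S$, $\vec e$, $\vec x$ and a proper initial segment of $\vec s$. If $N$ is as in (3), then $\omega_1^N=\omega_1$, and we may choose $\vec s$ and $\vec e$ in $N$. So (3) holds for a set of ordinals $a\in N$ coding $\vec S,\vec s,\vec e$ and a real $r$ coding $\vec x$.

To show (2), it suffices to find a system that is definable over $H_{\omega_2}$ from a parameter, and then run the above argument with that system. For $0<\gamma<\omega_2$, $i<\omega_1$ and $n<\omega$, let $t_\gamma(\omega\cdot i+n)$ be the $\beta<\gamma$ such that
$$h_\beta(\delta)=e_{h_\gamma(\delta)}(n)\quad\text{for all but nonstationarily many }\delta\in S_i,$$
and let it be $0$ if there is no such $\beta$. By (b), there is at most one such $\beta$. If $\beta<\gamma$, then by (b) again, there is $n$ such that the displayed equation holds on a stationary subset of $T$, and this set contains some $S_i$ modulo $\ns$. So $t_\gamma$ maps $\omega_1$ onto $\gamma$. By (c), $t_\gamma$ does not depend on the system used to compute the canonical functions. Proper initial segments of systems belong to $H_{\omega_2}$, and $\ns$ is definable there. Thus $\gamma\mapsto t_\gamma$ is definable over $H_{\omega_2}$ from $\vec S$ and $\vec e$, as desired. Since $H_{\omega_2}\in L(\p(\omega_1))$, the set $\p(\omega_1)$ can be well-ordered in $L(\p(\omega_1))$, so that model satisfies choice.

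Finally, (4) follows from (1) and Shelah's theorem that $2^{\aleph_0}=2^{\aleph_1}$ when $\ns$ is $\omega_1$-dense, whose derivation we recall. Devlin and Shelah \cite{ds} proved that if $2^{\aleph_0}<2^{\aleph_1}$, then for every $G:2^{<\omega_1}\to2$ there is $g:\omega_1\to2$ such that for every $u:\omega_1\to2$, the set $\{\delta : G(u\rest\delta)=g(\delta)\}$ is stationary. For limit $\delta$, regard $v:\delta\to2$ as coding two sets $a,c\subseteq\delta$ on the even and odd ordinals. Let $G(v)=0$ if $(\vec S,c)$ accepts $(\delta,a)$, and let $G$ take the value $1$ in all other cases. Given any $g$, let $A=\{\delta : g(\delta)=1\}$, and let $C$ be a club contained in the set $D$ of Lemma~\ref{correct}. If $u$ codes $A$ and $C$, then $G(u\rest\delta)\neq g(\delta)$ for club many $\delta$. Therefore $2^{\aleph_0}=2^{\aleph_1}$.
\end{proof}

The real $r$ in (3) cannot be omitted. After adding a Cohen real, every club contains a club of the ground model, and every stationary set contains a stationary set of the ground model. So a dense family for $\ns$ remains dense, and we may take $N$ to be the ground model.

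\begin{corollary}
\label{saturated}
Suppose $\ns$ is saturated, $T\subseteq\omega_1$ is stationary, and $\ns\rest T$ has density $d$. Then $2^{\aleph_0}\leq\aleph_2\cdot\cov(d)$. If $d<\aleph_\omega$, then $2^{\aleph_1}=\max(d,\aleph_2)$.
\end{corollary}

\begin{proof}
By Proposition~\ref{bounding} and Lemma~\ref{base}, $\cof(\ns\rest T)\leq\aleph_2$, so the first claim follows from Corollary~\ref{cofinality}. If $d<\aleph_\omega$, it gives $2^{\aleph_0}\leq\max(d,\aleph_2)<\aleph_\omega$. Jech and Prikry \cite{jp} showed that if there is a normal saturated ideal on $\omega_1$ and $2^{\aleph_0}<\aleph_{\omega_1}$, then $2^{\aleph_1}=\max(2^{\aleph_0},\aleph_2)$. Thus $2^{\aleph_1}\leq\max(d,\aleph_2)$. The reverse inequality holds because $d\leq2^{\aleph_1}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{bt}
J.~E. Baumgartner and A.~D. Taylor, \emph{Saturation properties of ideals in generic extensions. II}, Trans. Amer. Math. Soc. \textbf{271} (1982), 587--609.

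\bibitem{cv}
A.~E. Caicedo and B.~Veli\v ckovi\'c, \emph{The bounded proper forcing axiom and well orderings of the reals}, Math. Res. Lett. \textbf{13} (2006), 393--408.

\bibitem{cs}
J.~Cummings and S.~Shelah, \emph{Cardinal invariants above the continuum}, Ann. Pure Appl. Logic \textbf{75} (1995), 251--268.

\bibitem{ds}
K.~J. Devlin and S.~Shelah, \emph{A weak version of $\diamondsuit$ which follows from $2^{\aleph_0}<2^{\aleph_1}$}, Israel J. Math. \textbf{29} (1978), 239--247.

\bibitem{dense}
M.~Eskew, \emph{Dense ideals and cardinal arithmetic}, J. Symb. Log. \textbf{81} (2016), 789--813.

\bibitem{laver}
M.~Eskew, \emph{Saturated ideals from Laver collapses}, arXiv preprint, 2024.

\bibitem{eh}
M.~Eskew and Y.~Hayut, \emph{Dense ideals}, arXiv:2410.14359.

\bibitem{gs}
M.~Gitik and S.~Shelah, \emph{Forcings with ideals and simple forcing notions}, Israel J. Math. \textbf{68} (1989), 129--160.

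\bibitem{jech}
T.~Jech, \emph{Set theory}, third millennium ed., Springer, Berlin, 2003.

\bibitem{jp}
T.~Jech and K.~Prikry, \emph{Ideals over uncountable sets: application of almost disjoint functions and generic ultrapowers}, Mem. Amer. Math. Soc. \textbf{18} (1979), no.~214.

\bibitem{lietz}
A.~Lietz, \emph{Forcing ``$\mathrm{NS}_{\omega_1}$ is $\omega_1$-dense'' from large cardinals}, arXiv preprint, 2024.

\bibitem{shelah}
S.~Shelah, \emph{Around classification theory of models}, Lecture Notes in Mathematics, vol. 1182, Springer, Berlin, 1986.

\bibitem{woodin}
W.~H. Woodin, \emph{The axiom of determinacy, forcing axioms, and the nonstationary ideal}, second revised ed., De Gruyter, Berlin, 2010.

\end{thebibliography}
\end{document}
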